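\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pdd}{\mathsf{pdd}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Popular Differences for Four-Point Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a finite set $P\subseteq\ZZ^r$, how many translates of a single dilate $d\cdot P$, $d\neq0$, must a subset of $[N]^r$ of density $\alpha$ contain? Sah, Sawhney, and Zhao determined the sets $P$ for which the answer is the random count $\alpha^{|P|}N^r$.

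We show that for every other $P$ the answer is at most $\alpha^{|P|+1-o(1)}N^r$, and this gap is best possible. For convex quadrilaterals in $\ZZ^2$ we improve their bound $\alpha^{5-o(1)}N^2$ to $\alpha^{6-o(1)}N^2$. In the other direction, we show that for squares, and for all parallelograms, the answer is at least $(\alpha^8-o(1))N^2$.
\end{abstract}

\maketitle

\section{Introduction}

Green \cite{Gr05} showed that every subset of $[N]=\{1,\dots,N\}$ of density $\alpha$ contains at least $(\alpha^3-o(1))N$ three-term progressions sharing one nonzero common difference. Green and Tao \cite{GT10} proved the analogous bound for four-term progressions. Both results had ergodic precursors in the work of Bergelson, Host, and Kra \cite{BHK}.

Sah, Sawhney, and Zhao \cite{SSZ} studied the question for an arbitrary \emph{pattern}, that is, a finite set $P\subseteq\ZZ^r$. Following them, let $\pdd_P(\alpha)$ be the largest number $\rho$ with the following property. For each $\epsilon>0$ and all large $N$, every $A\subseteq[N]^r$ with $|A|\ge\alpha N^r$ admits an integer $d\ne0$ such that
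\[
|\{v\in\ZZ^r: v+d\cdot P\subseteq A\}|\ge(\rho-\epsilon)N^r.
\]
Call a four-point subset of $\ZZ$ \emph{symmetric} if it has the form $\{a,a+b,a+c,a+b+c\}$. The following is known, where $o(1)$ in an exponent refers to $\alpha\to0$.

\begin{theorem}\label{thm:known}
Let $P\subseteq\ZZ^r$ with $|P|\ge3$.
\begin{enumerate}
\item If $r=1$ and $P$ has three points or is a symmetric four-point set, then $\pdd_P(\alpha)=\alpha^{|P|}$ \cite{Gr05,GT10}.
\item If $P$ consists of three non-collinear points of $\ZZ^2$, then $\pdd_P(\alpha)=\alpha^{4+o(1)}$ \cite{Man,FSSSZ,Ber}.
\item In all other cases $\pdd_P(\alpha)\le\alpha^{c_P\log(1/\alpha)}$ for some $c_P>0$ and all $\alpha<1/2$, except possibly for non-symmetric four-point subsets of $\ZZ$ and for four points in strictly convex position in $\ZZ^2$ \cite{BHK,FSSSZ,SSZ}.
\end{enumerate}
\end{theorem}

For the two exceptional families, \cite{SSZ} gives the upper bounds $(1-c)\alpha^4$ and $\alpha^{5-o(1)}$ respectively, the first with computer assistance. This completes the classification of the patterns with $\pdd_P(\alpha)=\alpha^{|P|}$. We improve both bounds, and we prove a polynomial lower bound for parallelograms. See Table~\ref{tab}.

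\begin{table}[ht]
\centering
\begin{tabular}{llll}
Four-point pattern & Bound in \cite{SSZ} & New bound & Reference\\
\midrule
Non-symmetric, in $\ZZ$ & $\le(1-c)\alpha^4$ & $\le\alpha^{5-o(1)}$ & Theorem~\ref{thm:1d}\\
Strictly convex, in $\ZZ^2$ & $\le\alpha^{5-o(1)}$ & $\le\alpha^{6-o(1)}$ & Theorem~\ref{thm:2d}\\
Parallelogram, in $\ZZ^2$ & no polynomial lower bound & $\ge\alpha^8$ & Theorem~\ref{thm:lower}
\end{tabular}
\medskip
\caption{Old and new bounds on $\pdd_P(\alpha)$.}\label{tab}
\end{table}

We start in one dimension. The next theorem is proved in Section~\ref{sec:1d}.

\begin{theorem}[Four points on a line]\label{thm:1d}
If $P\subseteq\ZZ$ has four points and is not symmetric, then $\pdd_P(\alpha)\le\alpha^{5-o(1)}$.
\end{theorem}

Together with Theorem~\ref{thm:known} and the bound of \cite{SSZ} for convex quadrilaterals, this turns the classification \cite[Corollary~1.10]{SSZ} into a gap theorem. By Theorem~\ref{thm:known}(2), the size of the gap cannot be increased.

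\begin{corollary}
For every pattern $P$, either $\pdd_P(\alpha)=\alpha^{|P|}$ for all $\alpha$, or $\pdd_P(\alpha)\le\alpha^{|P|+1-o(1)}$.
\end{corollary}

In the plane we gain a further power of $\alpha$. The proof is in Section~\ref{sec:2d}.

\begin{theorem}[Convex quadrilaterals]\label{thm:2d}
If $P\subseteq\ZZ^2$ consists of four points in strictly convex position, then $\pdd_P(\alpha)\le\alpha^{6-o(1)}$.
\end{theorem}

In view of Theorem~\ref{thm:known}(3), one might expect a superpolynomial upper bound for every planar pattern with four points. Our main result shows that there is none for squares. The question of a polynomial bound for squares appears, in the finite field model, among the comments on popular corners in Green's problem list \cite{GrOpen}. The lower bounds noted in \cite{SSZ} come from the multidimensional Szemer\'edi theorem.

\begin{theorem}[Parallelograms]\label{thm:lower}
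If $P\subseteq\ZZ^2$ is the vertex set of a nondegenerate parallelogram, then $\pdd_P(\alpha)\ge\alpha^8$ for all $0<\alpha<1$.
\end{theorem}

We deduce this from an ergodic theorem, which is an analogue for squares of Chu's theorem on corners \cite{Chu}. A \emph{Bohr neighborhood} in $\ZZ^r$ is a set containing $\{u:\norm{u\cdot\theta_j}<\eta\text{ for }j\le s\}$ for some $\theta_1,\dots,\theta_s\in\TT^r$ and $\eta>0$. Here $\TT=\mathbb R/\ZZ$ and $\norm{\cdot}$ is the distance to the nearest integer.

\begin{theorem}\label{thm:erg}
Let $T,S$ be commuting invertible measure-preserving transformations of $(X,\mu)$ that generate an ergodic $\ZZ^2$-action. For every measurable $A$, every $\epsilon>0$ and every Bohr neighborhood $B\subseteq\ZZ$, there is a nonzero $n\in B$ with
\[
\mu(A\cap T^{-n}A\cap S^{-n}A\cap T^{-n}S^{-n}A)\ge\mu(A)^8-\epsilon.
\]
\end{theorem}

Furstenberg's correspondence principle does not turn such a statement into a bound on $\pdd$, because an ergodic component sees only a small part of $[N]^2$. In Section~\ref{sec:corr} we give a correspondence principle that does. Theorem~\ref{thm:erg} is proved in Section~\ref{sec:erg}. Its main external input is Austin's description \cite{Aus} of characteristic factors for three directions in $\ZZ^2$.

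Two questions remain open. First, we do not determine the exponent for parallelograms, which lies between $6$ and $8$. Second, we do not decide whether $\pdd_P$ is polynomial for non-symmetric four-point subsets of $\ZZ$, or for convex quadrilaterals other than parallelograms. By Theorem~\ref{thm:eq} and projection to a line, it would be superpolynomially small for all of them if Ruzsa's problem on equations of genus one \cite{Ruz} had a positive answer.

\section{Averaging over the common difference}\label{sec:avg}

The quadratic constructions of \cite{BHK,SSZ} at a scale $1/M$ put all their copies of $P$ on a proportion $O(1/M)$ of the differences $d$. In this section we show how to spread these copies evenly over all $d$, which saves a factor of about $M$. Averages over a Bohr set of differences were already related to linear equations by Donoso, Le, Moreira, and Sun \cite{DLMS}. Here we need a bound for each individual $d$.

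By \cite[Proposition~2.2]{SSZ}, applying an invertible rational affine map to $P$ costs only a constant factor in $\alpha$. So in Sections~\ref{sec:avg}--\ref{sec:2d} we assume that $0\in P$ and that the coordinates of the points of $P$ have no common factor. Implied constants may depend on $P$, the notation $o(1)$ refers to $M\to\infty$, and $p$ is a prime that is large in terms of $M$. For a finite abelian group $G$, a set $A\subseteq G^r$ and $d\in G$, put
\[
t_A(d)=\Pr_{v\in G^r}\big(v+(k_1d,\dots,k_rd)\in A\text{ for all }(k_1,\dots,k_r)\in P\big).
\]

We use one fact about equidistribution. Let $q_1,\dots,q_s$ be linearly independent polynomials over $\FF_p$, of degree at most two and without constant terms. For uniformly random $x$, the point $(q_j(x)/p)_{j\le s}$ becomes equidistributed in $\TT^s$ as $p\to\infty$, uniformly in the $q_j$. This follows from Weyl's criterion and the Gauss sum bound.

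\begin{lemma}\label{lem:thick}
Fix integers $c_i$ with sum zero and a constant $C\ge1$. Suppose that $W\subseteq[M]$ contains only constant solutions of $\sum c_iy_i=0$. Then there is a finite union of intervals $\Omega\subseteq\TT$ of measure $\Theta(|W|/M)$ such that any $y_i\in\Omega$ with $\norm{\sum c_iy_i}\le C/M$ lie within $1/M$ of each other.
\end{lemma}

\begin{proof}
Let $H=C+4+\sum|c_i|$. After discarding all but a constant proportion of $W$ and translating, we have $W\subseteq[0,M/H^3]$. Let $\Omega=\bigcup_{j\in W}[Hj/M,(Hj+1)/M]$. If $y_i$ lies in the interval indexed by $j_i$, then $|\sum c_iy_i|<1/2$. Hence $\norm{\sum c_iy_i}\le C/M$ gives $H|\sum c_ij_i|\le C+\sum|c_i|<H$. So $\sum c_ij_i=0$, and the $j_i$ are all equal.
\end{proof}

\begin{lemma}\label{lem:beh}
Fix distinct nonzero integers $k_1,k_2$ and $C\ge1$. There is a finite union of intervals $\Omega\subseteq\TT$ of measure $M^{-o(1)}$ with the following property. If $y,\ell,w\in\TT$ satisfy $\norm w\le C/M$ and $y+k\ell+k^2w\in\Omega$ for $k=0,k_1,k_2$, then $\norm{k_1\ell}=O(1/M)$.
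\end{lemma}

\begin{proof}
The three points $y_0,y_1,y_2$ satisfy
\begin{equation}\label{eq:three}
(k_2-k_1)y_0-k_2y_1+k_1y_2=k_1k_2(k_2-k_1)w.
\end{equation}
Behrend's construction \cite{Beh,Ruz} gives a subset of $[M]$ of size $M^{1-o(1)}$ on which the left side vanishes only at constant triples. Lemma~\ref{lem:thick} then gives $\Omega$ with $\norm{y_1-y_0}\le1/M$.
\end{proof}

We write elements of $\FF_p^2$ as $x=(x_1,x_2)$ and $d=(d_1,d_2)$. The identity behind all our constructions is
\begin{equation}\label{eq:quad}
(x_1+kd_1)(x_2+kd_2)=x_1x_2+k(x_1d_2+x_2d_1)+k^2d_1d_2.
\end{equation}

\begin{proposition}\label{prop:avg}
Suppose that the first coordinates of the points of $P\subseteq\ZZ^r$ take at least three values. Fix an integer $D\ne0$ and constants $C\ge1$, $a>0$ and $0<b\le5$. Suppose that for all large $M$ and $p$ there is a set $E\subseteq(\FF_p^2)^r$ of density at least $M^{-a-o(1)}$ such that, whenever $d_1d_2\ne0$,
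\[
t_E(d)\le M^{-b+o(1)},\qquad\text{and}\qquad t_E(d)=0\ \text{ unless }\ \norm{Dd_1d_2/p}\le C/M.
\]
Then $\pdd_P(\alpha)\le\alpha^{(b+1)/a-o(1)}$.
\end{proposition}

\begin{proof}
Let $0,k_1,k_2$ be distinct first coordinates of points of $P$. Put $R=M^6$, and let $\mathcal L$ be the set of primes in $(R,2R]$. For $\lambda\in\mathcal L$, let $E_\lambda$ be the preimage of $E$ under the map $(x_1,x_2)\mapsto(\lambda x_1,x_2)$, applied in each of the $r$ coordinates. Thus $t_{E_\lambda}(d)=t_E(\lambda d_1,d_2)$.

Take $\Omega$ from Lemma~\ref{lem:beh} with $R$ in place of $M$. Let $E'$ be the set of points of $(\FF_p^2)^r$ whose first coordinate $x$ has $Dx_1x_2/p\in\Omega$. Its density is $M^{-o(1)}$. Let $A_\lambda$ be the intersection of $E_\lambda$ with a translate of $E'$, chosen so that $A_\lambda$ has density at least $M^{-a-o(1)}$. We claim that
\begin{equation}\label{eq:avg}
\EE_{\lambda\in\mathcal L}\,t_{A_\lambda}(d)\le M^{-b-1+o(1)}\qquad\text{for all nonzero }d\in\FF_p^2.
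\end{equation}

Put $w=Dd_1d_2/p\in\TT$. Suppose first that $\norm w\le1/R$. By \eqref{eq:quad} and Lemma~\ref{lem:beh}, a copy of $P$ in $E'$ forces $\norm{Dk_1(x_1d_2+x_2d_1)/p}=O(1/R)$. This linear form in $x$ is nonzero, so $t_{E'}(d)=O(M^{-6})$, which suffices.

Now suppose that $\norm w>1/R$, so that $d_1d_2\neq0$. Since $|\mathcal L|=R^{1-o(1)}$, it is enough to show that $\norm{\lambda w}\le C/M$ for only $O(R/M)$ primes $\lambda\in\mathcal L$. By Dirichlet's theorem there is a reduced fraction $s/q$ with $q\le4R$ and $\norm{w-s/q}\le1/(4qR)$. Our assumption on $w$ gives $q\ge2$. For a prime $\lambda\ne q$ in $\mathcal L$ we have $\norm{\lambda s/q}\ge1/q$ and $\norm{\lambda w-\lambda s/q}\le1/(2q)$. So $\norm{\lambda w}\le C/M$ implies $0<\norm{\lambda s/q}\le2C/M$. This leaves at most $4Cq/M$ residue classes modulo $q$, each containing at most $5R/q$ integers of $(R,2R]$. The claim follows.

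Next we combine the sets $A_\lambda$. By Behrend's construction there are a prime $K=R^{1+o(1)}$ and a set $W\subseteq\FF_K$ of size $|\mathcal L|$ that contains no triple $y,y+k_1d_0,y+k_2d_0$ with $d_0\ne0$. Fix a bijection $\lambda\colon W\to\mathcal L$ and let $G=\FF_K\times\FF_p^2$. Let $A\subseteq G^r$ consist of the pairs $(u,v)\in\FF_K^r\times(\FF_p^2)^r$ with $u_1\in W$ and $v\in A_{\lambda(u_1)}$. Then $A$ has density at least $M^{-a-o(1)}$. We have $t_A(d_0,d)=0$ when $d_0\ne0$, and \eqref{eq:avg} bounds $t_A(0,d)$. So $t_A\le M^{-b-1+o(1)}$ at every nonzero element of $G$.

Finally we pass to the integers. Put $n=Kp$ and $N=np$, so that $G\cong\ZZ/n\ZZ\times\ZZ/p\ZZ$. Identify $\{0,\dots,N-1\}$ with $G$ by sending $x'+nx''$, where $0\le x'<n$, to $(x',x'')$. Let $A'$ be the set of points of a translate of $A$ whose low digits $x'$ are all at most $cn$, where $c=c_P$ is small. For a suitable translate, $A'$ has density at least $M^{-a-o(1)}$.

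Suppose that $v+d\cdot P\subseteq A'$ for an integer $d\ne0$. Each coordinate of each point of $d\cdot P$ is within $cn$ of a multiple of $n$. Since the coordinates of $P$ have no common factor, $d=d'+nd''$ with $|d'|=O(cn)$. No carries occur, so the low and high digits of $v+d\cdot P$ form dilates of $P$ by $d'$ and $d''$. In particular $|d''|<p$, and $(d',d'')$ is a nonzero element of $G$ determined by $d$. Thus $A'$ contains at most $M^{-b-1+o(1)}N^r$ translates of $d\cdot P$. As $N$ can be arbitrarily large, $\pdd_P(M^{-a-o(1)})\le M^{-b-1+o(1)}$. The proposition follows because $\pdd_P$ is nondecreasing.
\end{proof}

\section{Four-point patterns in one dimension}\label{sec:1d}

In this section we prove Theorem~\ref{thm:1d}. Let $P=\{k_0,k_1,k_2,k_3\}$ with $k_0=0$, and let $c_0,\dots,c_3$ be nonzero integers proportional to the numbers $\prod_{j\ne i}(k_i-k_j)^{-1}$. Then $\sum c_ik_i^m=0$ for $m=0,1,2$.

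\begin{theorem}\label{thm:eq}
Let $0<\sigma<1$. Suppose that $[M]$ has a subset of size $M^{\sigma-o(1)}$ containing only constant solutions of $\sum c_iy_i=0$. Then $\pdd_P(\alpha)\le\alpha^{(3-\sigma)/(1-\sigma)-o(1)}$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:thick} gives a set $\Omega$ of measure $M^{\sigma-1+o(1)}$. Let $E=\{x\in\FF_p^2:x_1x_2/p\in\Omega\}$, which has density $M^{\sigma-1+o(1)}$. Suppose that $d_1d_2\neq0$ and $x+k_id\in E$ for all $i$. By \eqref{eq:quad}, the four corresponding points $y_i\in\Omega$ satisfy $\sum c_iy_i=0$, so they are within $1/M$ of each other. By \eqref{eq:three}, $\norm{Dd_1d_2/p}=O(1/M)$ with $D=k_1k_2(k_2-k_1)$.

Moreover $x_1x_2/p\in\Omega$, and $k_1(x_1d_2+x_2d_1)/p$ lies in an interval of length $2/M$ that depends only on $d$. By equidistribution, $t_E(d)\le M^{\sigma-2+o(1)}$. Now apply Proposition~\ref{prop:avg} with $a=1-\sigma$ and $b=2-\sigma$.
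\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1d}]
Two of the $c_i$ are positive and two are negative. If $\{i,j,l,m\}=\{0,1,2,3\}$, then $c_i+c_j=0$ if and only if $(k_i-k_l)(k_i-k_m)=(k_j-k_l)(k_j-k_m)$, that is, $k_i+k_j=k_l+k_m$. So no two of the $c_i$ sum to zero when $P$ is not symmetric. For every such equation, Ruzsa \cite[Theorem~7.3]{Ruz} constructed subsets of $[M]$ of size $M^{1/2-o(1)}$ with only constant solutions. Take $\sigma=1/2$ in Theorem~\ref{thm:eq}.
\end{proof}

\begin{remark}
For $P=\{0,1,2,4\}$ the equation is $8x+y=6z+3w$. Hametner and Solymosi \cite{HS} showed that $\sigma=\log_73$ is admissible for it, so $\pdd_P(\alpha)\le\alpha^{5.59}$ for small $\alpha$.
\end{remark}

\section{Convex patterns in two dimensions}\label{sec:2d}

In this section we prove Theorem~\ref{thm:2d}. The construction imposes one costly condition, on the non-symmetric bilinear form $x_1y_2$. This forces $d_1d_2/p$ to be close to a rational with bounded denominator. Two Behrend sets then give two further constraints at almost no cost.

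\begin{proof}[Proof of Theorem~\ref{thm:2d}]
Write $P=\{(k_i,l_i):0\le i\le3\}$ with $(k_0,l_0)=(0,0)$. No three of these points are collinear, so there are nonzero integers $\nu_i$ with $\sum\nu_i=\sum\nu_ik_i=\sum\nu_il_i=0$. Some pair of lines covers exactly three points of $P$, so the symmetric matrix $\sum\nu_i(k_i,l_i)^{\mathsf T}(k_i,l_i)$ is nonzero. After a generic linear change of coordinates we may therefore assume that the $k_i$ are distinct, that the $l_i$ are distinct, and that
\[
D=\sum\nu_ik_il_i\ne0.
\]
Let $C=\sum|\nu_i|$, and take $\Omega$ and $\Omega'$ from Lemma~\ref{lem:beh} for the pairs $(k_1,k_2)$ and $(l_1,l_2)$. Define
\[
E=\{(x,y)\in(\FF_p^2)^2:\ \norm{x_1y_2/p}\le1/M,\ \ Dx_1x_2/p\in\Omega,\ \ Dy_1y_2/p\in\Omega'\}.
\]
By equidistribution, $E$ has density $M^{-1-o(1)}$.

Suppose that $d_1d_2\ne0$ and $(x+k_id,y+l_id)\in E$ for all $i$. Then each of the four quantities
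\[
(x_1+k_id_1)(y_2+l_id_2)=x_1y_2+(k_id_1y_2+l_id_2x_1)+k_il_id_1d_2
\]
is within $p/M$ of a multiple of $p$. Summing with weights $\nu_i$ gives $\norm{Dd_1d_2/p}\le C/M$. Multiplying the identity by $D$ then gives
\[
\norm{D(k_id_1y_2+l_id_2x_1)/p}=O(1/M)\qquad(i=1,2).
\]
By \eqref{eq:quad} and Lemma~\ref{lem:beh}, we also have
\[
\norm{Dk_1(x_1d_2+x_2d_1)/p}=O(1/M),\qquad\norm{Dl_1(y_1d_2+y_2d_1)/p}=O(1/M).
\]
These four linear forms in $(x_1,x_2,y_1,y_2)$ are independent, because $k_1l_2\ne k_2l_1$ and $d_1d_2\ne0$. Together with $\norm{x_1y_2/p}\le1/M$, equidistribution gives $t_E(d)=O(M^{-5})$. Now apply Proposition~\ref{prop:avg} with $a=1$ and $b=5$.
\end{proof}

\section{From parallelograms to ergodic systems}\label{sec:corr}

In this section we deduce Theorem~\ref{thm:lower} from Theorem~\ref{thm:erg}. We observe a set along random shifts, an idea used by Tao and Ziegler \cite{TZ} for Gowers norms. The limiting system need not be ergodic. However, with two random shifts, every ergodic component inherits the global bound on the number of squares.

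\begin{proposition}\label{prop:corr}
Let $P\subseteq\ZZ^2$ be a nondegenerate parallelogram, $0<\alpha<1$ and $\epsilon>0$. There are an ergodic $\ZZ^2$-system $(X,\mu,T,S)$, a set $A$ with $\mu(A)\ge\alpha$, and a Bohr neighborhood $B$ such that
\[
\mu(A\cap T^{-n}A\cap S^{-n}A\cap T^{-n}S^{-n}A)\le\pdd_P(\alpha)+\epsilon\qquad\text{for all nonzero }n\in B.
\]
\end{proposition}

\begin{proof}
Let $\rho=\pdd_P(\alpha)$ and let $\eta>0$ be small. For arbitrarily large $N_0$ there is a subset of $[N_0]^2$ of density at least $\alpha$ containing at most $(\rho+\eta)N_0^2$ translates of $d\cdot P$ for each $d\ne0$. View it in $\FF_N^2$, where $N\ge N_0$ is a prime with $N=(1+o(1))N_0$. Then apply an affine map of $\FF_N^2$ taking $P$ to $\{0,1\}^2$. We obtain $A_N\subseteq\FF_N^2$ of density at least $\alpha-o(1)$ such that
\begin{equation}\label{eq:few}
F_d(v)=\prod_{k\in\{0,1\}^2}1_{A_N}(v+dk)\quad\text{has}\quad\EE_vF_d(v)\le\rho+O(\eta)\quad\text{when }0<\norm{d/N}\le2\eta.
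\end{equation}
The term $O(\eta)$ accounts for copies that wrap around.

Choose $v\in\FF_N^2$, $h,h'\in\{0,\dots,N-1\}$ and $t_1,t_2\in[0,1)$ uniformly and independently. With $\gamma=\sqrt2$, define for $m=(m_1,m_2)\in\ZZ^2$
\[
\phi(m)=\big(m_jh+\lfloor t_j+m_j\gamma\rfloor h'\big)_{j=1,2},\qquad\omega(m)=1_{A_N}(v+\phi(m)),\qquad\theta=\frac{h+\gamma h'}N\in\TT.
\]
Let $\ZZ^2$ act on $X=\{0,1\}^{\ZZ^2}\times\TT$ by shifts in the first factor and trivially in the second. The law of $(\omega,\theta)$ is invariant, since a shift only translates $v$ and rotates $t_1,t_2$. Let $\nu$ be a weak limit of these laws as $N\to\infty$, and let $A=\{\omega(0)=1\}$.

Fix $n\ne0$, let $n'$ be the integer nearest to $n\gamma$, and put $d=nh+n'h'\in\FF_N$. Let $F\colon\FF_N^2\to[0,1]$ be a function that may depend on $d$. We claim that for fixed $L$ and large $N$,
\begin{equation}\label{eq:var}
\EE\,\big|\EE_{m\in[L]^2}F(v+\phi(m))-\EE_uF(u)\big|^2=O_n(1/L).
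\end{equation}
Condition on $d,t_1,t_2$. Then $h'$ is still uniform, and $n\phi(m)=dm+h'\psi(m)$, where
\[
\psi(m)_j=n\lfloor t_j+m_j\gamma\rfloor-n'm_j=(n\gamma-n')m_j+O(|n|).
\]
Since $n\gamma\ne n'$, the map $m_j\mapsto\psi(m)_j$ is $O_n(1)$-to-one on $[L]$, and this remains true modulo $N$. So for nonzero $\xi\in\FF_N^2$, writing $e(x)=e^{2\pi ix}$,
\[
\EE_{h'}\big|\EE_me(\xi\cdot\phi(m)/N)\big|^2\le\Pr_{m,m'}\big(\xi\cdot\psi(m)\equiv\xi\cdot\psi(m')\bmod N\big)=O_n(1/L).
\]
Parseval's identity in $v$ now gives \eqref{eq:var}.

Apply \eqref{eq:var} to $F=1_{A_N}$, and let $N\to\infty$ and then $L\to\infty$. By the ergodic theorem, almost every ergodic component of $\nu$ gives $A$ measure at least $\alpha$.

Next suppose that $\norm{n\gamma}<\eta$. If $\norm{t_j+m_j\gamma}>\eta$ for $j=1,2$, then $\phi(m+nk)=\phi(m)+dk$ for all $k\in\{0,1\}^2$. For large $L$ this condition fails for at most $5\eta L^2$ points $m\in[L]^2$, whatever $t_1,t_2$ are. Hence
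\[
\EE_{m\in[L]^2}\prod_{k\in\{0,1\}^2}\omega(m+nk)\le\EE_{m\in[L]^2}F_d(v+\phi(m))+5\eta.
\]
Also $\norm{d/N}\le\norm{n\theta}+\eta$, and $d=0$ with probability $1/N$. So \eqref{eq:few} and \eqref{eq:var} give a constant $C=C_P$ such that
\[
\EE\Big[1_{\norm{n\theta}<\eta}\Big(\EE_{m\in[L]^2}\prod_k\omega(m+nk)-\rho-C\eta\Big)_+\Big]=O_n(L^{-1/2})+O(1/N).
\]
The integrand is lower semicontinuous on $X$, so the bound $O_n(L^{-1/2})$ holds for $\nu$. Let $L\to\infty$. Almost every ergodic component $\mu$ of $\nu$ has $\theta$ constant and satisfies $\int\prod_k\omega(nk)\,d\mu\le\rho+C\eta$ for all $n\ne0$ with $\norm{n\gamma}<\eta$ and $\norm{n\theta}<\eta$. Any such component proves the proposition when $C\eta\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Applying Theorem~\ref{thm:erg} to the system of Proposition~\ref{prop:corr} gives $\alpha^8-\epsilon\le\pdd_P(\alpha)+\epsilon$ for every $\epsilon>0$.
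\end{proof}

\section{Squares in ergodic systems}\label{sec:erg}

In this section we prove Theorem~\ref{thm:erg}. Informally, Austin's theorem says that squares are controlled by functions of $x$, $y$, $x-y$ and $x+y$, together with quadratic phases. We split each quadratic phase into functions of those four kinds and a skew-symmetric part. For small differences, the functions of $x-y$ and $x+y$ behave like independent random labels. Once these labels are fixed, the remaining count is bounded below by the Cauchy--Schwarz inequality.

All systems live on standard Borel spaces, which is no loss of generality. For a $\ZZ^r$-action $(T_u)$, write $T_uF=F\circ T_u$ and $\Delta_uF=T_uF\cdot\overline F$. Let $\cI_u$ be the $\sigma$-algebra of $T_u$-invariant sets and $\cK$ the Kronecker factor. Put $k_0=(0,0)$, $k_1=(1,0)$, $k_2=(0,1)$, $k_3=(1,1)$, and for bounded functions $f_i$ define
\[
I_n(f_0,f_1,f_2,f_3)=\int\prod_{i=0}^3T_{nk_i}f_i\,d\mu.
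\]
The symbol $\EE_n$ denotes the limit of the averages over $n\in[N]$, or $[N]^r$, along a fixed nonprincipal ultrafilter.

From now on $u\to0$ means convergence along the filter of Bohr neighborhoods. If $u\to0$ and $k$ is a positive integer, then eventually $k$ divides $u$, and $u/k\to0$. For $\TT$-valued expressions, we write $\beta\sim\beta'$ if $\beta-\beta'$ tends to $0$ as all the variables tend to $0$.

A \emph{$(B,\eta)$-kernel} is a trigonometric polynomial $w\ge0$ with nonnegative coefficients such that $\EE_nw(n)=1$ and $\EE_nw(n)1_{n\notin B}\le\eta$. One exists for every Bohr neighborhood $B$ and $\eta>0$: normalize a high power of $\prod_j\cos^2(\pi n\cdot\theta_j)$. By Herglotz's theorem, every positive definite sequence $c$ satisfies
\begin{equation}\label{eq:pd}
\EE_nw(n)c(n)\ge\EE_nc(n).
\end{equation}

\subsection{Quadratic functions}

The following definition is a local version of the Conze--Lesigne equation.

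\begin{definition}
A unimodular function $F$ on a $\ZZ^r$-system is \emph{quadratic with form $\beta\colon\ZZ^r\times\ZZ^r\to\TT$} if for every $\epsilon>0$ there are a Bohr neighborhood $B$ and a set $X'$ of measure at least $1-\epsilon$ such that
\[
|\Delta_u\Delta_vF(x)-e(\beta(u,v))|\le\epsilon\quad\text{whenever }u,v\in B\text{ and }x,T_ux,T_vx,T_{u+v}x\in X'.
\]
\end{definition}

This property passes to extensions and to almost every ergodic component. Quadratic functions form a group under multiplication, and their forms add. We have $\norm{\Delta_u\Delta_vF-e(\beta(u,v))}_2\to0$ as $u,v\to0$. Consequently
\[
\beta(u,v)\sim\beta(v,u),\qquad\beta(u+u',v)\sim\beta(u,v)+\beta(u',v).
\]
In particular $\beta(u,v)\sim k\beta(u/k,v)$, so $k\beta\sim0$ implies $\beta\sim0$ for any integer $k\neq0$.

\begin{lemma}\label{lem:kron}
In an ergodic system, a unimodular function $F$ is $\cK$-measurable if and only if it is quadratic with form $\beta\sim0$.
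\end{lemma}

\begin{proof}
The forward direction is Lusin's theorem on a compact group. Conversely, choose $B$ with $\norm{T_v\Delta_uF-\Delta_uF}_2\le\epsilon$ for all $u,v\in B$, and let $w$ be a $(B,\epsilon)$-kernel. For $u\in B$, the function $\Delta_uF$ is within $3\epsilon$ of $\EE_vw(v)T_v\Delta_uF$. By the mean ergodic theorem, the latter lies in a finite-dimensional space $V$ of eigenfunctions that does not depend on $u$. So $\{T_uF:u\in B\}$ lies within $3\epsilon$ of a bounded subset of $FV$. Finitely many translates of $B$ cover $\ZZ^r$, and $\epsilon$ is arbitrary. Hence the orbit of $F$ is totally bounded in $L^2$, which means that $F$ is $\cK$-measurable.
\end{proof}

\begin{lemma}\label{lem:nil}
The $\sigma$-algebra of a two-step nilsystem is generated by quadratic functions.
\end{lemma}

\begin{proof}
Let the system be $G/\Gamma$, with $T_u$ given by $\tau_u\in G$, and let $G_2=[G,G]$. The compact abelian group $H=G_2/(G_2\cap\Gamma)$ acts freely, and the quotient is the compact abelian group $Z=G/G_2\Gamma$. The $\sigma$-algebra is generated by the unimodular Borel functions $F$ that satisfy $F(cx)=\xi(c)F(x)$ for some character $\xi$ of $H$ and all $c\in H$. Fix such an $F$.

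As $u\to0$, the image of $\tau_u$ in $Z$ tends to the identity. So $\tau_u=\epsilon_uc_u\gamma_u$ with $\epsilon_u\to1$, $c_u\in G_2$ and $\gamma_u\in\Gamma$. For $x=g\Gamma$ we have
\[
\tau_ux=c_u[\gamma_u,g]\,\epsilon_ux,\qquad\tau_u\tau_vx=c_uc_v[\gamma_u,g][\gamma_v,g][\gamma_u,\epsilon_v]\,\epsilon_u\epsilon_vx.
\]
Therefore
\[
\Delta_u\Delta_vF(x)=\xi([\gamma_u,\epsilon_v])\,F(\epsilon_u\epsilon_vx)\,\overline{F(\epsilon_ux)}\,\overline{F(\epsilon_vx)}\,F(x).
\]
By Lusin's theorem, $F$ is uniformly continuous on a compact $H$-invariant set $X'$ of measure close to $1$. This shows that $F$ is quadratic, with $e(\beta(u,v))=\xi([\gamma_u,\epsilon_v])$.
\end{proof}

\begin{definition}
A quadratic function $\chi$ on a $\ZZ^2$-system is \emph{skew} if its form $\beta$ satisfies $\beta(mk_1,nk_1)\sim0$ and $\beta(mk_2,nk_2)\sim0$, and $b(m,n)=\beta(mk_1,nk_2)$ satisfies $b(m,n)\sim-b(n,m)$.
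\end{definition}

Skew functions form a group. By Lemma~\ref{lem:kron}, this group contains all unimodular $\cK$-measurable functions. For a skew function and fixed $u,v\in\ZZ^2$, additivity gives
\begin{equation}\label{eq:det}
\beta(mu,nv)\sim\det(u,v)\,b(m,n).
\end{equation}
Also $b(n,n)\sim4b(n/2,n/2)\sim0$. Hence
\begin{equation}\label{eq:par}
\norm{T_{nk_3}\chi-\overline\chi\cdot T_{nk_1}\chi\cdot T_{nk_2}\chi}_2\to0\qquad\text{as }n\to0.
\end{equation}
Let $\cY$ be the $\sigma$-algebra generated by $\cI_{(1,0)}$, $\cI_{(0,1)}$ and the skew functions. Note that $\cK\subseteq\cY$. Put
\[
\cZ_0=\cZ_3=\cY\vee\cI_{(1,1)},\qquad\cZ_1=\cZ_2=\cY\vee\cI_{(1,-1)}.
\]

\begin{lemma}\label{lem:split}
Let $F$ be a quadratic function on an ergodic $\ZZ^2$-system $X$. There is an ergodic extension in which $F$ is both $\cZ_0$-measurable and $\cZ_1$-measurable.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of forms, up to $\sim$, of quadratic functions on ergodic $\ZZ$-systems. Taking ergodic joinings shows that $\mathcal D$ is a group. Suppose that $\gamma$ is realized on $(Y,R)$, and consider $Y\times\{0,1\}$ with the map $(y,0)\mapsto(y,1)\mapsto(Ry,0)$. There the same function has the form $\gamma(m/2,n/2)$, and four times this form is $\gamma$. So every element of $\mathcal D$ can be halved in $\mathcal D$.

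Let $\beta$ be the form of $F$. For $u\in\ZZ^2$, the form $\beta_u(m,n)=\beta(mu,nu)$ lies in $\mathcal D$, as one sees on a typical ergodic component of $T_u$. Hence there is $\gamma\in\mathcal D$ with
\[
2\gamma(m,n)\sim(\beta_{k_3}-\beta_{k_1}-\beta_{k_2})(m,n)\sim\beta(mk_1,nk_2)+\beta(nk_1,mk_2).
\]

Given $\delta\in\mathcal D$ and a surjective homomorphism $\ell\colon\ZZ^2\to\ZZ$, let $\ZZ^2$ act through $\ell$ on a system realizing $\delta$, and take an ergodic joining with $X$. This adjoins a quadratic function with form $\delta(\ell(u),\ell(v))$ that is invariant under $\ker\ell$. For each choice of sign, adjoin functions $F_1,F_2,F_3$ corresponding to
\[
(\ell(u),\delta)=(u_1,\ \beta_{k_1}\mp\gamma),\qquad(u_2,\ \beta_{k_2}\mp\gamma),\qquad(u_1\pm u_2,\ \pm\gamma).
\]
The form of $\chi=F\,\overline{F_1F_2F_3}$ is $\sim0$ at $(mk_1,nk_1)$ and at $(mk_2,nk_2)$. At $(mk_1,nk_2)$ it is $\beta(mk_1,nk_2)-\gamma(m,n)$, which is antisymmetric by the choice of $\gamma$. So $\chi$ is skew. The two factorizations $F=\chi F_1F_2F_3$ prove the lemma.
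\end{proof}

\subsection{Characteristic factors}

We use two structure theorems.

\begin{theorem}[Host--Kra \cite{HK}]\label{thm:hk}
Every ergodic $\ZZ$-system has a factor $Z_2$, an inverse limit of two-step nilsystems, such that every bounded $\phi$ with $\EE(\phi\mid Z_2)=0$ satisfies $\EE_m\EE_n|\int\Delta_m\Delta_n\phi\,d\mu|^2=0$.
\end{theorem}

\begin{theorem}[Austin {\cite[Theorem~1.1]{Aus}}]\label{thm:aus}
Every ergodic $\ZZ^2$-system has an ergodic extension with a factor $\mathcal N$, an inverse limit of two-step nilsystems, such that $\EE_nI_n(f_0,f_1,f_2,f_3)=0$ whenever, for some $i$,
\[
\EE\Big(f_i\ \Big|\ \mathcal N\vee\bigvee_{j\ne i}\cI_{k_i-k_j}\Big)=0.
\]
\end{theorem}

Austin states his theorem without ergodicity. He gives a single extension in which the corresponding factors are characteristic for the $L^2$ averages of $\prod_{j=1}^3T_{np_j}f_j$, for every triple such that no three of $0,p_1,p_2,p_3$ are collinear. His factor $\mathcal N$ is an inverse limit of direct integrals of two-step pro-nilsystems. To obtain the version above, take the $p_j$ to be the differences from $k_0$ and then from $k_1$, and pass to a typical ergodic component. The last step is valid because the averages converge in every component \cite{Tao}.

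\begin{proposition}\label{prop:char}
Every ergodic $\ZZ^2$-system has an ergodic extension in which $\EE_ne(n\theta)I_n(f_0,f_1,f_2,f_3)=0$ for all $\theta\in\TT$ whenever $\EE(f_i\mid\cZ_i)=0$ for some $i$.
\end{proposition}

\begin{proof}
Starting from the given system $X_0$, we build a tower of ergodic extensions $X_0,X_0',X_1,X_1',\dots$. Let $X_j'$ be the extension of $X_j$ from Theorem~\ref{thm:aus}. By Lemma~\ref{lem:nil}, countably many quadratic functions generate its factor $\mathcal N$. By Bessel's inequality and separability, there are only countably many $\theta$ for which the multilinear form $\EE_ne(n\theta)I_n$ is not identically zero on $X_j'$. Form $X_{j+1}$ by applying Lemma~\ref{lem:split} to each of these quadratic functions, and by adjoining, for each such $\theta$, a unimodular eigenfunction $\xi$ with $T_{k_1}\xi=e(\theta)\xi$. Let $X$ be the inverse limit of the tower.

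In $X$, the factor $\cZ_i$ contains the $i$th factor of Theorem~\ref{thm:aus} for every $X_j'$. So if $\EE(f_i\mid\cZ_i)=0$, then $\EE_nI_n$ vanishes at the projections of $f_0,\dots,f_3$ to $X_j'$. Letting $j\to\infty$ proves the case $\theta=0$.

For general $\theta$, either $\EE_ne(n\theta)I_n$ vanishes identically on every $X_j'$, and hence on $X$, or $X$ has an eigenfunction $\xi$ as above. In the second case $e(n\theta)I_n(f_0,f_1,f_2,f_3)=I_n(\overline\xi f_0,\xi f_1,f_2,f_3)$. Since $\xi$ is $\cY$-measurable, the case $\theta=0$ applies.
\end{proof}

\subsection{Counting squares with small difference}

As in \cite{BHK,Chu}, we weight the difference $n$ towards a small Bohr neighborhood. Let $\mathbf m$ be a weak-$*$ cluster point of the functionals $c\mapsto\EE_nw(n)c(n)$ on $\ell^\infty(\ZZ)$, where $w$ is a $(B,\eta)$-kernel, $B$ shrinks and $\eta\to0$. Then $\mathbf m$ is a mean that gives full mass to $B\setminus\{0\}$ for every Bohr neighborhood $B$. It annihilates any $c$ such that $\EE_ne(n\theta)c(n)=0$ for all $\theta$. On an ergodic $\ZZ^2$-system, define
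\[
\Lambda(f_0,f_1,f_2,f_3)=\mathbf m\big(I_n(f_0,f_1,f_2,f_3)\big).
\]
The form $\Lambda$ is multilinear and is nonnegative on nonnegative functions. It is $L^1$-continuous in each argument when the others are fixed, and jointly $L^4$-continuous. We will often move factors between its four slots. A $T_{k_i-k_j}$-invariant factor can be moved between slots $i$ and $j$. A $\cK$-measurable factor $\kappa$ can be moved to any slot, since $T_u\kappa\to\kappa$ in $L^2$ as $u\to0$.

Call a bounded function $F$ \emph{$(u,v)$-uniform} if the sequence
\[
\psi(m)=\norm{\EE(\Delta_{mu}F\mid\cI_v)}_2^2=\EE_n\int\Delta_{mu}\Delta_{nv}F\,d\mu
\]
has $\EE_m\psi(m)=0$. This says that a box seminorm of Host \cite{Host} vanishes. The second expression shows that $\psi$ is positive definite, so its Ces\`aro averages converge.

\begin{lemma}\label{lem:vdc}
Let $\{i,j,l,o\}=\{0,1,2,3\}$. If $f_o=1$ and $f_i$ is $(k_i-k_j,k_i-k_l)$-uniform, then $\Lambda(f_0,f_1,f_2,f_3)=0$.
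\end{lemma}

\begin{proof}
Put $u=k_i-k_j$, $v=k_i-k_l$ and $x_n=e(n\theta)\,T_{nu}f_i\cdot T_{n(u-v)}f_l$. Then $e(n\theta)I_n=\int f_jx_n\,d\mu$. The mean ergodic theorem gives $|\EE_n\langle x_{n+m},x_n\rangle|\le\norm{f_l}_\infty^2\psi(m)^{1/2}$, where $\psi$ is the sequence attached to $f_i$. By van der Corput's lemma, $\EE_ne(n\theta)I_n=0$ for all $\theta$.
\end{proof}

In the next lemma, $u,v,z$ are the differences between one vertex of the square and the other three. They are primitive and pairwise independent. The factor $\cI_z$ is an ergodic system for the group $\ZZ^2/\ZZ z\cong\ZZ$, and $Z_2$ refers to this system. Part (3) is a version of the symmetry argument of Green and Tao \cite{GT08}.

\begin{lemma}\label{lem:unif}
Let $\phi$ be bounded and $T_z$-invariant, and let $\chi$ be skew.
\begin{enumerate}
\item If $\EE(\phi\mid\cK)=0$, then $\phi$ is $(u,v)$-uniform.
\item If $\EE(\phi\mid Z_2)=0$, then $\chi\phi$ is $(u,v)$-uniform.
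\item If $\phi$ is quadratic and $\chi$ is not $\cK$-measurable, then $\chi\phi$ is $(u,v)$-uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\EE(\Delta_{mu}\phi\mid\cI_v)$ is invariant under the finite-index subgroup generated by $v$ and $z$. So $\psi(m)=\sum_\xi|\langle T_{mu}\phi,\xi\phi\rangle|^2$, where $\xi$ runs over a fixed finite set of eigenfunctions. The spectral measure of $\phi$ on $\TT^2$ has no atoms and is supported on $\{\theta:z\cdot\theta=0\}$, where the map $\theta\mapsto u\cdot\theta$ is finite-to-one. Thus $\phi$ has continuous spectral measure for $T_u$, and $\EE_m\psi(m)=0$ by Wiener's lemma.

For (2) and (3), assume $|\phi|\le1$ and put $F=\chi\phi$. Suppose that its sequence $\psi$ has mean $\delta>0$. Apply \eqref{eq:pd} with a $(B,\delta/4)$-kernel. It shows that, for every Bohr neighborhood $B$, the set
\[
B^*=\{m\in B:\psi(m)\ge\delta/2\}
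\]
satisfies $\EE_m1_{B^*}(m)>0$.

(2) Choose $B$ such that $\Delta_{mu}\Delta_{nv}\chi$ is within $\delta/8$ of a unimodular constant in $L^2$ for all $m,n\in B$. Let $w$ be a $(B,\delta/8)$-kernel. For $m\in B$, applying \eqref{eq:pd} in the variable $n$ gives
\[
\psi(m)\le\EE_nw(n)\int\Delta_{mu}\Delta_{nv}F\,d\mu\le\norm w_\infty\,\EE_n\Big|\int\Delta_{mu}\Delta_{nv}\phi\,d\mu\Big|+\frac\delta4.
\]
The vectors $u$ and $v$ are nonzero in $\ZZ^2/\ZZ z$. So by Theorem~\ref{thm:hk}, the first term on the right has mean zero in $m$. This contradicts $\EE_m1_{B^*}(m)>0$.

(3) Here $F$ is quadratic, with form $\beta_F$ say. Given $\epsilon>0$, choose $B$ such that for $m,n\in B$,
\[
\norm{T_{nv}\Delta_{mu}F-e(\beta_F(mu,nv))\Delta_{mu}F}_2\le\epsilon.
\]
Choose it also so small that $\beta_F(mu,nv)$ is additive in $m$, up to an error $\epsilon$, on signed sums of four elements of $B$. Projecting to $\cI_v$ gives $|1-e(\beta_F(mu,nv))|\,\psi(m)^{1/2}\le\epsilon$. Hence $\norm{\beta_F(mu,nv)}=O_\delta(\epsilon)$ for all $n\in B$ and $m\in B^*$, and then also for $m\in B^*+B^*-B^*-B^*$. Since $B^*$ has positive upper density, this last set is a Bohr neighborhood by Bogolyubov's lemma (see \cite{Fol}). Therefore $\beta_F(mu,nv)\sim0$.

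By \eqref{eq:det}, this says that $\det(u,v)\,b(m,n)+\beta_\phi(mu,nv)\sim0$, where $b$ belongs to $\chi$. Modulo $z$ we have $u=qy$ and $v=q'y$ for some $y\in\ZZ^2$ and integers $q,q'$. So $\beta_\phi(mu,nv)\sim qq'\beta_\phi(my,ny)$ is symmetric in $m$ and $n$. As $b$ is antisymmetric, we get $2\det(u,v)\,b\sim0$, and hence $b\sim0$. Then the form of $\chi$ is $\sim0$, and $\chi$ is $\cK$-measurable by Lemma~\ref{lem:kron}. This is a contradiction.
\end{proof}

We can now evaluate $\Lambda$ on products of skew functions and invariant functions.

\begin{proposition}\label{prop:count}
Let $\chi_0,\dots,\chi_3$ be skew. For $i<j$, let $\phi_{ij}=\phi_{ji}$ be bounded and $T_{k_i-k_j}$-invariant. Put $f_i=\chi_i\prod_{j>i}\phi_{ij}$ and
\[
\kappa_0=\chi_0\overline{\chi_3},\qquad\kappa_1=\chi_1\chi_3,\qquad\kappa_2=\chi_2\chi_3.
\]
If $\kappa_0,\kappa_1,\kappa_2$ are all $\cK$-measurable, then
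\[
\Lambda(f_0,f_1,f_2,f_3)=\int\kappa_0\kappa_1\kappa_2\prod_{i<j}\EE(\phi_{ij}\mid\cK)\,d\mu.
\]
Otherwise $\Lambda(f_0,f_1,f_2,f_3)=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:par}, we may replace $(\chi_0,\chi_1,\chi_2,\chi_3)$ by $(\kappa_0,\kappa_1,\kappa_2,1)$.

Suppose that some $\kappa_i$ is not $\cK$-measurable. Move factors so that slot $3$ contains $1$ and slot $i$ contains exactly $\kappa_i\phi_{i3}$. By Theorem~\ref{thm:hk} and Lemma~\ref{lem:nil}, $\phi_{i3}$ is the sum of a bounded function orthogonal to $Z_2$ and an $L^1$-limit of linear combinations of quadratic functions, all invariant under $T_{k_i-k_3}$. Lemma~\ref{lem:unif}(2),(3) and Lemma~\ref{lem:vdc} give $\Lambda=0$.

Otherwise the $\kappa_i$ can be moved freely. For any $i\ne o$, move factors so that slot $o$ contains $1$ and slot $i$ contains exactly $\phi_{io}$. By Lemma~\ref{lem:unif}(1) and Lemma~\ref{lem:vdc}, we may replace $\phi_{io}$ by $\EE(\phi_{io}\mid\cK)$, which has the same invariance. After six such replacements, every factor can be moved to slot $0$.
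\end{proof}

\begin{lemma}\label{lem:box}
Let $y,y_0,\dots,y_3$ be bounded and $\cY$-measurable, with $y$ real.
\begin{enumerate}
\item If $\tau$ and $\sigma$ are bounded and are invariant under $T_{(1,1)}$ and $T_{(1,-1)}$ respectively, then
\[
\Lambda(y_0\tau,y_1\sigma,y_2,y_3)=\Lambda\big(y_0\,\EE(\tau\mid\cK)\,\EE(\sigma\mid\cK),y_1,y_2,y_3\big).
\]
Moreover $\EE(\tau\mid\cY)=\EE(\tau\mid\cK)$ and $\EE(\sigma\mid\cY)=\EE(\sigma\mid\cK)$.
\item $\Lambda(y,y,y,y)\ge\int\EE(y\mid\cK)^4\,d\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider products $\chi ac$, where $\chi$ is skew, $a$ is bounded and $T_{(0,1)}$-invariant, and $c$ is bounded and $T_{(1,0)}$-invariant. Their linear span is an algebra closed under conjugation, so it is dense in $L^4(\cY)$. When $y_i=\chi_ia_ic_i$, Proposition~\ref{prop:count} applies with
\[
\phi_{02}=a_0a_2,\quad\phi_{13}=a_1a_3,\quad\phi_{01}=c_0c_1,\quad\phi_{23}=c_2c_3,\quad\phi_{03}=\tau,\quad\phi_{12}=\sigma.
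\]
It shows that $\tau$ and $\sigma$ may be replaced by their projections to $\cK$, which is the identity in (1). The remaining assertions of (1) are the cases where three of the four slots on the left contain $1$.

For (2), it suffices to show that $\Lambda(y,\overline y,\overline y,y)\ge\int|\EE(y\mid\cK)|^4\,d\mu$ when $y$ is a finite sum of such products. Write $y=\sum_s\chi_sg_s$, where $\chi_0=1$ and no ratio of two different $\chi_s$ is $\cK$-measurable. Here each $g_s$ is a finite sum $\sum_j\kappa_ja_jc_j$ with $\kappa_j$ unimodular and $\cK$-measurable. By Proposition~\ref{prop:count}, only terms with the same $s$ in all four slots survive, and in these terms $\chi_s$ cancels. So
\[
\Lambda(y,\overline y,\overline y,y)=\sum_s\Lambda(g_s,\overline{g_s},\overline{g_s},g_s).
\]
Let $\mu=\int\mu_z\,dz$ be the disintegration over $\cK$. Fix $s$ and put $G_z(p,q)=\sum_j\kappa_j(z)a_j(p)c_j(q)$. Proposition~\ref{prop:count} and two applications of the Cauchy--Schwarz inequality give
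\begin{align*}
\Lambda(g_s,\overline{g_s},\overline{g_s},g_s)
&=\iint G_z(p,q)\,\overline{G_z(p',q)}\,\overline{G_z(p,q')}\,G_z(p',q')\,d\mu_z^{\otimes4}\,dz\\
&\ge\int\Big|\int G_z\,d\mu_z^{\otimes2}\Big|^4dz\ \ge\ 0.
\end{align*}
Finally, apply Proposition~\ref{prop:count} to $\Lambda(\kappa y,1,1,1)=\int\kappa y\,d\mu$, where $\kappa$ is an arbitrary unimodular $\cK$-measurable function. It shows that $\EE(y\mid\cK)(z)=\int G_z\,d\mu_z^{\otimes2}$ for the function $G_z$ belonging to $s=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
We may pass to the extension of Proposition~\ref{prop:char}. Let $f=1_A$. Since $\mathbf m$ gives full mass to $B\setminus\{0\}$, it suffices to prove that $\Lambda(f,f,f,f)\ge\mu(A)^8$. By Proposition~\ref{prop:char}, $\Lambda(f,f,f,f)=\Lambda(g,h,h,g)$, where $g=\EE(f\mid\cZ_0)$ and $h=\EE(f\mid\cZ_1)$.

We claim that any $[0,1]$-valued functions $g$ and $h$, measurable with respect to $\cZ_0$ and $\cZ_1$ respectively, satisfy
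\begin{equation}\label{eq:final}
\Lambda(g,h,h,g)\ge\Big(\int\EE(g\mid\cY)\,\EE(h\mid\cY)\,d\mu\Big)^4.
\end{equation}
This completes the proof, because for our $g$ and $h$ the right side is $(\int\EE(f\mid\cY)^2\,d\mu)^4\ge\mu(A)^8$.

By approximation, we may assume in \eqref{eq:final} that $g=\sum_sg_s1_{C_s}$ and $h=\sum_th_t1_{D_t}$. Here $(C_s)$ and $(D_t)$ are finite partitions into sets of $\cI_{(1,1)}$ and $\cI_{(1,-1)}$ respectively, and $g_s,h_t$ are $\cY$-measurable with values in $[0,1]$. Put $\rho_{st}=\EE(1_{C_s}\mid\cK)\,\EE(1_{D_t}\mid\cK)$, so that $\sum_{s,t}\rho_{st}=1$. Move the indicators from slots $3$ and $2$ to slots $0$ and $1$, and apply Lemma~\ref{lem:box}(1). This gives
\[
\Lambda(g,h,h,g)=\sum_{s,t}\Lambda(g_s1_{C_s},h_t1_{D_t},h_t,g_s)=\sum_{s,t}\Lambda(\rho_{st}g_s,h_t,h_t,g_s).
\]
Both $g_s$ and $h_t$ are at least $g_sh_t$. So each term is at least $\Lambda(y,y,y,y)$ with $y=\rho_{st}^{1/4}g_sh_t$. By Lemma~\ref{lem:box}(2) and Jensen's inequality,
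\[
\Lambda(g,h,h,g)\ge\int\sum_{s,t}\rho_{st}\,\EE(g_sh_t\mid\cK)^4\,d\mu\ge\Big(\int\sum_{s,t}\rho_{st}\,g_sh_t\,d\mu\Big)^4.
\]
The last assertion of Lemma~\ref{lem:box}(1) gives $\sum_{s,t}\rho_{st}g_sh_t=\EE(g\mid\cY)\,\EE(h\mid\cY)$. This proves \eqref{eq:final}.
\end{proof}

\end{document}
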